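# Random gravity water waves up to almost the kinetic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional gravity waves in deep water, with period $2\pi R$ and Gaussian initial data of amplitude $\varepsilon$. We prove that, with high probability, the solution stays smooth and uniformly close to a linear wave with corrected dispersion law for times up to $\min(R,\varepsilon^{-4+\delta})$, for every $\delta>0$. The period may be any power of $1/\varepsilon$, so that the total energy is large.

## 1 Introduction

We consider a random sea: gravity waves in deep water, with a large period $2\pi R$ and independent Gaussian Fourier modes. The amplitude has size $\varepsilon\ll1$, while the total energy, of size $\varepsilon^2R$, is large. Wave turbulence theory [Ha] presupposes that such waves stay smooth and nearly Gaussian until the kinetic time $\varepsilon^{-4}$. For a one-dimensional surface, Deng, Ionescu and Pusateri [DIP1, DIP2] proved regularity and propagation of randomness up to time $\varepsilon^{-8/3+\delta}$, and posed the problem of reaching $\varepsilon^{-4}$. They also found Feynman diagrams that diverge beyond their time, and left open whether these cancel.

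We reach the time $\varepsilon^{-4+\delta}$, for every $\delta>0$, for the full water wave system with a smooth spectrum. The endpoint $\delta=0$ is not obtained.

There are two obstacles. The first is the divergence just mentioned. To avoid it we expand observables instead of solutions, and put the Liouville operator in Wick form (for Wick polynomials in kinetic theory, see [LM]). The Dyachenko–Zakharov cancellation [DZ, CW] then lets us remove the dangerous term of this operator by a conjugation. The remaining graphs are estimated by power counting in the manner of Weinberg [We], with the new feature that two scales are counted at once. The cancellation between nearby values of the spectrum, and the cutting of vertices with a small gap, come from Deng and Hani [DH1, DH2]. Integration over free momenta is as in [LS], and the square root gain for each time integration is analogous to [BDH].

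The second obstacle is that the energy inequality of [DIP1] stops at time $\varepsilon^{-3}$. We replace it by the adiabatic invariance of the total action of the short waves. The total action of a group of fast modes can be corrected to high order without small divisors, a technique used for oscillator systems in [BGG, Ma]; pseudodifferential versions appear in [BGMR, BFP]. Our stability scheme uses two frequency cutoffs, an $L^2$ estimate for the error, and a merely polynomial bound for high derivatives. In this it is close to that of Lü [Lu] for the quasilinear MMT equation. For water waves one must also control the stretching of the surface, and this again requires randomness.

Kinetic times have been reached for Schrödinger equations in higher dimension [LS, DH1]. In one dimension, the diagrammatic results [Va, DIP2, VW, Lu] do not pass the power $2/3$ of the kinetic time. For the Benjamin–Ono equation, [AHS] reaches the kinetic time up to logarithms by means of an explicit solution formula.

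For the present system, lifespans $\varepsilon^{-3}$ are known when a Sobolev norm has size $\varepsilon$ [BFP]. See also [BGMS, HXC] for random and for nonresonant data. Those results concern a fixed period and small total energy. For large energy, [DIP2] is the best result known to us.

Section 2 states Theorem 1 and Corollary 1. Section 3 constructs an approximate solution (Theorem 2), and Section 4 shows that the true solution follows it. Section 5 contains some remarks. The proofs of several lemmas are in the appendices.

## 2 Description of the model and main results

On $\mathbb T_R=\mathbb R/2\pi R\mathbb Z$, the elevation $h$ and the surface potential $\psi$ satisfy
$$
\partial_th=G(h)\psi,\qquad \partial_t\psi=-h-\tfrac12\psi_x^2+\tfrac12(1+h_x^2)B^2. \tag{1}
$$
Here $G(h)$ is the Dirichlet–Neumann operator of $\{y<h(x)\}$, and
$$
B=\frac{G(h)\psi+h_x\psi_x}{1+h_x^2},\qquad V=\psi_x-Bh_x
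$$
are the vertical and horizontal velocities at the surface. The Hamiltonian is $H=\frac12\int(\psi G(h)\psi+h^2)$. We take $h,\psi$ of zero mean, a condition preserved by the flow. With $D=-i\partial_x$ and $u=h+i|D|^{1/2}\psi$, we write (1) as $\partial_tu=F(u)$.

The data have the same form as in [DIP2]:
$$
u_{\rm in}(x)=\varepsilon R^{-1/2}\sum_{k\in R^{-1}\mathbb Z\setminus\{0\}}\sqrt{n(k)}\,g_k\,e^{ikx}. \tag{2}
$$
The $g_k$ are independent standard complex Gaussians, and $n\ge0$ is a fixed Schwartz function. Define
$$
\nu=\omega+\varepsilon^2\gamma,\qquad \omega(k)=|k|^{1/2},\qquad
\gamma(k)=k\int\operatorname{sgn}(k')\,\omega(k')\min(|k|,|k'|)\,n(k')\,dk' .
$$
The correction $\gamma$ is the classical Stokes shift [LP]. Put $u_{\rm lin}(t)=e^{-it\nu(D)}u_{\rm in}$.

Fix $0<\delta<1$ and $A>0$. Throughout,
$$
2\le R\le\varepsilon^{-A},\qquad T=\min(R,\varepsilon^{-4+\delta}).
$$
*With high probability* means with probability at least $1-\exp(-\varepsilon^{-c})$ for $\varepsilon<\varepsilon_0$, where $c,\varepsilon_0>0$ do not depend on $R$.

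**Theorem 1.** *For every integer $s\ge0$, with high probability the solution of (1), (2) exists and is smooth on $[0,T]$, and*
$$
\sup_{0\le t\le T}\|u(t)-u_{\rm lin}(t)\|_{C^s}\le\varepsilon^{1+\delta/5}.
$$

**Corollary 1.** *Write $u=\sum u_ke^{ikx}$. With high probability, for all $t\le T$,*
$$
\|u(t)\|_{C^s}\le\varepsilon^{1-\delta},\qquad\sum_k\big||u_k(t)|^2-|u_k(0)|^2\big|\le\varepsilon^{2+\delta/6}.
$$

The time $T$ exceeds that of [DIP2] whenever $R\ge\varepsilon^{-8/3}$, and it equals $\varepsilon^{-4+\delta}$ for $R\ge\varepsilon^{-4}$. On the other hand, [DIP2] requires only a $C^1$ spectrum with polynomial decay.

## 3 Proof of Theorem 1: the approximate solution

The probabilistic part of the proof is contained in the following statement.

**Theorem 2.** *There is $C_0=C_0(A)$ with the following property. For all integers $M,s$ there is $\kappa\in(0,1)$ such that, for every integer $\ell$, with high probability there is a smooth function $v$ on $[0,T]\times\mathbb T_R$, of zero mean in $x$, satisfying:*

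*(a) $\|v-u_{\rm lin}\|_{C^s}\le\frac12\varepsilon^{1+\delta/5}$, and $|\partial_t^i\partial_x^jv|\le\varepsilon^{1/2}$ for $i+j\le\ell$.*

*(b) $\|v(0)-u_{\rm in}\|_{H^s}+\|\partial_tv-F(v)\|_{H^s}\le\varepsilon^M$.*

*(c) Let $t_1\le T$, and let $e$ have zero mean, unit $L^2$ norm and frequencies $|k|\le K:=\varepsilon^{-\kappa}$. Then there is $y(t)$ with*
$$
\|y\|_{H^s}\le\varepsilon^{-C_0},\qquad\|y(t_1)-e\|_{H^s}+\|\partial_ty-DF(v)y\|_{H^s}\le\varepsilon^M .
$$

*(d) If $V_v$ is the horizontal velocity of $v$, the flow $\dot X=V_v(t,X)$, $X(0)=\alpha$, satisfies $\frac12\le\partial_\alpha X\le2$.*

We choose large integers $J,N$ and small numbers $\kappa,\kappa_0$, in this order. Only $\kappa_0\le\kappa/2$ depends on $\ell$. We write $X\prec Y$ if $|X|\le C'K^CY$, where $C,C'$ are independent of $\varepsilon,R$, and $C$ is also independent of $\kappa,\kappa_0$. Such losses are therefore arbitrarily small powers of $\varepsilon$. Set
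$$
\theta=\varepsilon T^{1/4}\le\varepsilon^{\delta/4},\qquad K_0=\varepsilon^{-\kappa_0}.
$$
Let $n_0$ be $n$ smoothly cut off to $|k|\le K_0$, and let $a^0_k=\sqrt{n_0(k)}\,g_k$. With high probability, the cutoff changes $u_{\rm in}$ by less than any given power of $\varepsilon$ in any given Sobolev norm. All frequencies in this section will be $O(K)$.

### 3.1 The formal scheme

Write $u=\varepsilon a$ with $a=R^{-1/2}\sum a_ke^{ikx}$. Put $a_k^+=a_k$, $a_k^-=\bar a_k$ and $\partial_k^\sigma=\partial/\partial a_k^\sigma$. A *form* and a *field* of degree $d$ are, respectively, expressions
$$
R^{1-d/2}\sum_{\sigma\cdot k=0}m(\sigma,k)\prod_{i=1}^da_{k_i}^{\sigma_i},\qquad
R^{-d/2}\sum m(\sigma,k)\,e^{i(\sigma\cdot k)x}\prod_{i=1}^da_{k_i}^{\sigma_i},
$$
with symbol $m\prec1$. The $i$-th *leg* has sign $\sigma_i$, frequency $k_i$ and momentum $\sigma_ik_i$. We use
$$
\Omega=\sum\sigma_i\nu(k_i),\qquad\mu=\min|k_i|,\qquad\Pi=\prod|k_i|^{1/4}.
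$$
The rescaled Hamiltonian is $\mathcal H=H/(\pi\varepsilon^2)=\sum_{j\ge2}\varepsilon^{j-2}H_j$, where the $H_j$ are forms and $H_2=\sum|a_k|^2$. It generates (1) through the bracket
$$
L_Qf=\{f,Q\}=-i\sum_k\omega(k)\big(\partial_k^+f\,\partial_k^-Q-\partial_k^-f\,\partial_k^+Q\big).
$$
If $Q$ is a form, $L_Q$ maps forms to forms and fields to fields. Let $\Delta=\sum n_0(k)\partial_k^+\partial_k^-$. The next lemma is proved in Appendix A.

**Lemma 1.** *There are forms $\chi_3,\chi_4$ such that $\mathcal T=e^{\varepsilon^2L_{\chi_4}}e^{\varepsilon L_{\chi_3}}$ satisfies $\mathcal T\mathcal H=H_2+\sum_{j\ge4}\varepsilon^{j-2}Z_j$ as a formal series, with forms $Z_j$ of degree $j$. Moreover:*

*(i) $Z_4=R^{-1}\sum_{k_1+k_2=k_3+k_4}\tau(k)\,a_{k_1}a_{k_2}\bar a_{k_3}\bar a_{k_4}$. The symbol $\tau$ is real, vanishes unless $k_1k_2k_3k_4>0$, and is locally Lipschitz on that set, with $\tau\prec\Pi^2$ and $\nabla\tau\prec\mu^{-1/2}$.*

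*(ii) $\Delta Z_4-\sum(\gamma/\omega)(k)|a_k|^2$ has symbol $\prec1/R$.*

*(iii) The symbol of $Z_5$ is $\prec\Pi$.*

Let $H_\nu=\sum(\nu/\omega)(k)|a_k|^2$, and define $H_{\rm int}$ by
$$
H_\nu+H_{\rm int}=H_2+\sum_{j=4}^{J+2}\varepsilon^{j-2}Z_j .
$$
Write $L_\nu,L_{\rm int}$ for the corresponding operators. With a formal parameter $z$, set
$$
\sum_{r\ge0}z^r\,\mathcal U_r(t)=e^{-z\varepsilon L_{\chi_3}}e^{-z\varepsilon^2L_{\chi_4}}e^{t(L_\nu+zL_{\rm int})}. \tag{3}
$$
This series preserves products and brackets. At $z=1$ it formally expresses a function of the normal form variables at time $t$ in terms of the original data.

### 3.2 Wick form of the expansion

For a polynomial $f$, the orthogonality of Wick monomials gives
$$
\mathbb E|f(a^0)|^2=\sum_\alpha\frac{n_0^\alpha}{\alpha!}\,\big|\partial^\alpha(e^\Delta f)(0)\big|^2, \tag{4}
$$
where $\alpha$ runs over multi-indices in $(\sigma,k)$. We therefore conjugate all operators by $e^\Delta$.

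**Definition 1.** A *vertex* of degree $d$ and order $\rho$ is an operator
$$
\theta\,T^{-\rho/4}R^{1-d/2}\sum_{\sigma\cdot k=0}m(\sigma,k)\prod_{i\notin I}a_{k_i}^{\sigma_i}\prod_{i\in I}\partial_{k_i}^{-\sigma_i},\qquad m\prec1,
$$
where $I\ne\emptyset$ and all legs in $I$, except at most one, have frequency $O(K_0)$. The legs in $I$ are *incoming* and the others are *outgoing*. A vertex without outgoing legs is a *sink*.

Taking $[L_\nu,\cdot\,]$ multiplies the symbol by $-i\Omega$. Conjugation by $e^\Delta$ replaces $a_k^\sigma$ with $a_k^\sigma+n_0(k)\partial_k^{-\sigma}$. Hence each monomial of $e^\Delta Q$, with coefficient $m$, contributes to $e^\Delta L_Qe^{-\Delta}$ one term for each $I\ne\emptyset$, with coefficient $im\Gamma_I$, where
$$
\Gamma_I=\sum_{i\in I}\sigma_i\,\omega(k_i)\prod_{l\in I\setminus\{i\}}n_0(k_l). \tag{5}
$$
In particular $\varepsilon\chi_3$ gives vertices of order 1 and odd degree, and $\varepsilon^2\chi_4$ gives vertices of order 2 and even degree. For $H_{\rm int}$ we have the following lemma, proved in Appendix B.

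**Lemma 2.** *One has $e^\Delta L_{\rm int}e^{-\Delta}=L'+[L_\nu,\mathcal D]$, where $\mathcal D$ is a sink of degree 4 and order 2. Each $\operatorname{ad}_{\mathcal D}^jL'$, $j\ge0$, is a finite sum of vertices with $\rho\ge2$ and $d\equiv\rho\pmod 2$. They have these properties.*

*(i) If $\rho=2$, then $d=4$, $|I|\le3$ and $m\prec|\tau\Gamma_I|$. On the support of $\tau$, $|k_1-k_3||k_1-k_4|\prec|\Omega|$.*

*(ii) If $\rho=3$, then $d\in\{3,5\}$ and $m\prec\Pi$.*

*(iii) If a sink has $\rho=4$, and its legs are divided into pairs $(i,i')$ of opposite signs, then $m\prec\max|k_i-k_{i'}|^{1/2}$.*

Sinks commute with one another. Therefore
$$
e^\Delta e^{t(L_\nu+zL_{\rm int})}=e^{-z\mathcal D}\exp\Big(t\big(L_\nu+z\,e^{z\operatorname{ad}_{\mathcal D}}L'\big)\Big)\,e^{z\mathcal D}e^\Delta. \tag{6}
$$
The purpose of (6) is that no sink of order 2 is integrated in time.

### 3.3 Estimate for the variances

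**Lemma 3.** *Let $f$ be a field, $r\le N$ and $t\le T$, and evaluate at $a=a^0$ and at any point $x$.*

*(i) One has*
$$
\mathbb E|\mathcal U_r(t)f|^2+\sum_{\sigma,\,|k|\le2K}\mathbb E|\partial_k^\sigma\,\mathcal U_r(t)f|^2\prec\theta^{2r}.
$$

*(ii) If $f$ is cubic with symbol $\prec\Pi$, then for every interval $\mathcal I\subset[0,T]$,*
$$
\mathbb E\Big|\int_{\mathcal I}\mathcal U_r(t)f\,dt\Big|^2\prec|\mathcal I|\,\theta^{2r}.
$$

*Proof. Step 1: reduction to graphs.* Insert (6) in (3) and expand the exponential containing $t$ in a Dyson series. Its vertices carry factors $e^{-it_v\Omega_v}$ and are called *dynamic*. The vertices from the other exponentials are *static*. Put
$$
\Lambda_v=(|\Omega_v|+1/T)^{-1/2}.
$$
A primitive of $e^{-it\Omega_v}$ has $C^{1/2+\kappa}[0,T]$ seminorm $\prec\Lambda_v$. Since $1/2+\kappa>1/2$, repeated use of Young's integration inequality [Yo] gives
$$
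\int_{t_1\in\mathcal I}\int_{0<t_j<\dots<t_1}e^{-i\sum t_v\Omega_v}\,dt\ \prec\ |\mathcal I|^{1/2}\,T^{(j-1)/2}\prod_v\Lambda_v. \tag{7}
$$
In case (ii) we have $\mathcal De^\Delta f=0$. We then take $t$ itself as the outermost variable in (7), with the phase $\Omega$ of the monomial of $e^\Delta f$.

It suffices to treat one product of vertices applied to one homogeneous part of $e^\Delta f$. Formula (4) expresses its second moment through finitely many graphs. Their nodes are linearly ordered: a root $o$ representing $f$, then the vertices in order of application, then a mirror copy of these in reverse order, and finally a root $o'$. In the mirror half, incoming and outgoing legs are interchanged, and the image of a sink is called a *source*.

Each edge joins an outgoing leg to an incoming leg of a later node. Edges between the halves carry a factor $n_0$; for the gradient term, one such factor is replaced by $\mathbf 1_{|k|\le2K}$. Working from the middle towards the roots, Definition 1 shows that all frequencies are $O(K)$. We also join $o$ to $o'$ by two *dummy* edges, with momenta $O(K)$. The graph is then connected, and momentum is conserved at every node.

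Let $\operatorname{Av}$ denote a sum over momenta in this range, with a factor $1/R$ for each independent variable. The powers of $R$ in the definitions give exactly this normalization. It remains to prove
$$
\operatorname{Av}\prod_vW_v\prec1, \tag{8}
$$
where
$$
W_v=T^{-\rho/4}|m_v|\ \ \text{(static)},\qquad W_v=T^{(2-\rho)/4}|m_v|\Lambda_v\ \ \text{(dynamic)}.
$$
The roots have weight $1$ in case (i), and $\Pi_v\Lambda_v$ in case (ii). Dummy legs do not enter $\Pi$ or $\Omega$.

*Step 2: cutting.* Consider a dynamic vertex of order 2. After splitting the sum into two parts and relabelling, we may assume $|q|\le|p|$, where $q=k_1-k_3$ and $p=k_1-k_4$. By Lemma 2(i),
$$
W_v\prec(|q||p|+1/T)^{-1/2}. \tag{9}
$$
Call each of the pairs $\{1,3\}$, $\{2,4\}$ *opening* if both legs are outgoing, and *closing* if both are incoming. Since the vertex is neither a sink nor a source, the pairs are not both opening or both closing.

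If one pair is closing and the other opening, (5) and $\tau\prec\Pi^2$ give $\tau\Gamma_I\prec|q|$. Then $W_v\prec1$, and we leave the vertex intact.

Otherwise we replace it by two consecutive nodes, one for each pair, joined by a *link* carrying the momentum $q$ and the weight (9). An opening node is placed second, and a closing node first. Thus no link joins a closing node to an opening node. From now on, edges and degrees do not include links.

Delete all links, and call the resulting connected pieces *components*. A component is *heavy* if it contains the roots, a sink, a source, or a node of odd degree. Otherwise it is *light*. All node weights in a light component are $\prec1$. For heavy components, Appendix C proves the following.

**Lemma 4.** *Fix the momenta of all links. For a heavy component, $\operatorname{Av}\prod W_v$, taken over its nodes and internal momenta, is $\prec T^{-1/2}$ if it does not contain the roots, and $\prec1$ if it does.*

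*Step 3: power counting.* For each link $e$, localize dyadically
$$
T^{-y_e}=\max(|p_e|,T^{-1/2}),\qquad T^{-x_e}=\max(|q_e|,T^{y_e-1}),
$$
after dividing the momenta by their upper bound $CK$. There are $\prec1$ choices. We may take $0\le y_e\le x_e$ and $x_e+y_e\le1$, and (9) is $\prec T^{(x_e+y_e)/2}$. For $0<\xi<1$ put
$$
E_\xi=\{e:x_e>\xi\},\qquad P_\xi=\{e:y_e>\xi\}.
$$

A light component has only even degrees, so it has an Eulerian circuit. Let $c_C$ be the momentum added along this circuit in the component $C$, and put $c_C=0$ for heavy components. With all other variables fixed,
$$
p_e=\pm c_C\pm c_{C'}+\text{const},
$$
where $C,C'$ contain the ends of $e$. For a set $P$ of links, let $r_p(P)$ be the rank of these linear forms. For a set $E$ of links, let $r_q(E)$ be the rank of $(q_e)_{e\in E}$ on the space of link momenta allowed by conservation.

Sum first over the light components, then over the heavy ones, and finally over the links. In the first and last sums, select independent forms greedily, beginning with the smallest. Since $1/R\le1/T$, each selected form contributes the length of its allowed interval. If $\mathfrak h$ is the number of heavy components not containing the roots, the left side of (8) is thus $\prec T^\beta$, with
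$$
\beta=-\frac{\mathfrak h}2+\int_0^1\Big(\frac{|E_\xi|+|P_\xi|}2-r_q(E_\xi)-r_p(P_\xi)\Big)d\xi .
$$
We pair $\xi<1/2$ with $1-\xi$. Write $E=E_\xi$, $P=P_\xi$ and $E'=E_{1-\xi}$. Then $P_{1-\xi}=\emptyset$, and $P,E'$ are disjoint subsets of $E$. So $\beta\le0$ follows from
$$
\Xi:=|E|+|P|+|E'|-2r_q(E)-2r_q(E')-2r_p(P)\le2\mathfrak h. \tag{10}
$$

*Step 4: proof of (10).* Call *$E$-clusters* the connected pieces left when only the links in $E$ are deleted. If $c(E)$ of them do not contain the roots, then $r_q(E)=|E|-c(E)$.

The first node of such a cluster has no incoming edge. It is therefore a source, or an opening node whose link lies in $E$ and leads to a cluster that begins earlier. Let $E_1$ be the set of links so obtained, and $b_1$ the number of clusters beginning with a source. Define $E_2,b_2$ in the same way from last nodes and sinks.

The sets $E_1,E_2$ are disjoint, by Step 2. Each $E_i$ is a forest on the clusters, and each of its trees contains exactly one cluster that contributes no link to $E_i$. Also,
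$$
2c(E)=|E_1|+|E_2|+b_1+b_2 .
$$
Likewise $2c(E')\le|E'|+b_1'+b_2'$. Put $g_i=|P\cap E_i|-r_p(P\cap E_i)$. Using $2r_p(P)\ge\sum_ir_p(P\cap E_i)$ and $|E_1\cup E_2\cup P|\le|E|$, we get
$$
\Xi\le\sum_{i=1,2}(b_i+g_i+b_i'). \tag{11}
$$

Since $P\cap E'=\emptyset$, the right side of (11) is additive over $E'$-clusters. Restrict all quantities to one of them, containing $j$ heavy components.

The set $P\cap E_i$ is a forest on the components. Let $j_i$ be the number of its trees, isolated components included, that contain a heavy component. In a tree with $l\ge1$ heavy components, the rank falls short of the number of links by at most $l-1$. A tree with none has full rank. Hence $g_i\le j-j_i$. The $E$-clusters counted by $b_i$, and that of the roots if present, contain heavy components lying in distinct trees. There are now three cases.

- If the $E'$-cluster contains the roots, then $j_i\ge b_i+1$ and $b_i'=0$. Its contribution to (11) is at most $2(j-1)$.
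- If it does not, and $b_1'=b_2'=0$, then $j_i\ge b_i$ gives a contribution at most $2j$.
- If $b_2'=1$, its last node is a sink. It then lies in the first half of the graph and contains no source. So $b_1=b_1'=0$ and $g_1\le j-1$, while $b_2+g_2\le j$. The contribution is again at most $2j$. The case $b_1'=1$ is symmetric.

Summing proves (10), and with it the lemma. ∎

### 3.4 Conclusion of the proof of Theorem 2

The random variables in Lemma 3 are polynomials of bounded degree. Gaussian hypercontractivity and a net of polynomial size therefore turn its estimates into bounds that hold with high probability, uniformly in $t,x,\mathcal I$, and simultaneously for polynomially many fields.

Let $\Psi$ be the series $\mathcal Ta$ truncated at order $\varepsilon^J$. Define
$$
b(t)=\sum_{r\le N}\mathcal U_r(t)a,\qquad v(t)=\varepsilon\Psi(b(t)).
$$
These are polynomials in the initial variables, which we evaluate at $a^0$. Their frequencies are then $O(K_0)$. Let $\nabla_a$ denote the gradient at $a^0$ in the variables with $|k|\le2K$.

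Since (3) preserves products, for a field $f$ of degree $d$ we have
$$
f(b(t))-\sum_{r\le N}\mathcal U_r(t)f\prec R^d\theta^N,
$$
and similarly for the gradient. Indeed, the difference consists of products of terms $\mathcal U_{r_i}a$ with $\sum r_i>N$, and each has Fourier coefficients of total size $\prec R\theta^{r_i}$. All the fields used below have degrees bounded in terms of $J$. We choose $N$ so large that all errors of this kind are $\prec\varepsilon^J$. Then
$$
|f(b(t))|+|\nabla_a[f(b(t))]|\prec1. \tag{12}
$$
In the same way, up to errors $\prec\varepsilon^J$, the function $b$ solves the equation with Hamiltonian $H_\nu+H_{\rm int}$, its gradient solves the linearized equation, and its components have the canonical brackets.

The map $\mathcal T$ preserves brackets and conjugates the two Hamiltonians. After truncation, these identities fail only by $\varepsilon^{J+1}$ times finite sums of fields, which (12) controls. The same is true of the identity $\Psi(b(0))=a$.

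Lemma 3 gives $v-\varepsilon e^{-it\nu(D)}a^0\prec\varepsilon\theta$, which yields the first part of (a). From the Dyson formula, $|\partial_t^i\partial_x^jv|\le C_{ij}\varepsilon^{-C}K_0^{i+j}$, with $C$ independent of $i,j$. Interpolation with $|v|\le\varepsilon^{3/4}$ gives the second part, if $\kappa_0$ is small.

By Lemma 5(i) below and Cauchy's inequalities, truncating the Taylor series of $F$ and $DF$ at this order gives errors $\prec R^C\varepsilon^{J/2}$. Taking $J$ large, we obtain (b), together with the analogous bound for $\nabla_a(\partial_tv-F(v))$.

For (c), let $\varphi$ be the real linear function of $u$ with $\{u,\varphi\}=e$, and put
$$
y(t)=\{v(t),\varphi(v(t_1))\},
$$
the bracket being taken in the initial variables at $a^0$. Only derivatives with $|k|\le K+CK_0\le2K$ contribute. By (12), $\|y\|_{H^s}\prec R^C$ with an absolute exponent $C$. The bracket identity gives the estimate for $y(t_1)-e$, and the bound for $\nabla_a(\partial_tv-F(v))$ gives the equation for $y$.

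For (d), we construct a density that is almost transported by the flow. The quantity $\partial_t|D|h+\partial_x(V(1+|D|h))$ has no linear part, and its quadratic part is
$$
\partial_x\big(h|D|\psi_x+\psi_x|D|h-|D|(h\psi_x)\big).
$$
The symbol of this expression vanishes unless the two momenta have opposite signs. It is then $\prec\mu\,|\omega(k_1)^2-\omega(k_2)^2|$. It can thus be divided by $\pm\omega(k_1)\pm\omega(k_2)$, and removed by a quadratic correction $\varrho_2$ with symbol $\prec\mu$. For $\varrho=1+|D|h+\varrho_2$, evaluated on $v$, (12) gives $\varrho-1\prec\varepsilon$ and
$$
\partial_t\varrho+\partial_x(V_v\varrho)-\varepsilon^3f_3(b)\prec\varepsilon^4
$$
with a cubic field $f_3$.

The symbol of $f_3$ is $\prec\Pi$. Indeed, by Appendix A the quadratic and cubic parts of $G(h)\psi$ have symbols $\prec\Pi^2$. The same then holds for the parts of $V$, $F$ and $\varrho$ that enter $f_3$.

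Along a trajectory we obtain
$$
\frac d{dt}\log(\varrho\,\partial_\alpha X)-\varepsilon^3f_3(b)(t,X)\prec\varepsilon^4 .
$$
Let $\mathbb H=-i\operatorname{sgn}D$ and $\bar X=X+(\mathbb Hh)(t,X)$. Then $\bar X-X\prec\varepsilon$, so we may replace $X$ by $\bar X$ in $f_3$. Since $\mathbb H|D|\psi=-\psi_x$, we also have $d\bar X/dt\prec\varepsilon^2$.

On a time interval of length at most $\varepsilon^{-2}$, Lemma 3(ii) shows that the time primitives of $f_3(b)$ and $\partial_xf_3(b)$ are $\prec\varepsilon^{-1}$. Integration by parts then gives $\int f_3(b)(t,\bar X)\,dt\prec\varepsilon^{-1}$ on that interval. Summing over such intervals,
$$
\log\partial_\alpha X\prec\varepsilon+\varepsilon^4T\le2\varepsilon^\delta .
$$
This proves (d). ∎

## 4 Proof of Theorem 1 and Corollary 1

The proof of Theorem 1 from Theorem 2 is deterministic. It uses two lemmas, proved in Appendix D.

**Lemma 5.** *(i) For each $k\ge0$, $G(h)$ is holomorphic in $h_x$ on a complex ball $\|h_x\|_{C^{k+1}}<c_k$. On this ball $\|G(h)\psi\|_{H^k}\le C_k\||D|^{1/2}\psi\|_{H^{k+1}}$, uniformly in $R$.*

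*(ii) If $h$ is real and $\|h_x\|_{C^{2m+4}}$ is small, then $\|G(h)-|D|\|_{H^{-m}\to H^m}\le C_mR^C$, with $C$ absolute.*

*(iii) Given $k$, if $\ell$ is large, the velocities $V,B$ of $v$ are $O(\varepsilon^{1/2})$ in $C^k_{t,x}$.*

Let $\lambda(k)$ be smooth, even, positive, and equal to $|k|$ for $|k|\ge1$. For $Y=(\eta,\phi)$ put $\|Y\|_\sigma=\|\eta\|_{H^{\sigma-1/4}}+\|\phi\|_{H^{\sigma+1/4}}$. At high frequency, $\|Y\|_0^2$ is comparable to the total wave action.

**Lemma 6.** *Let $V$ and $\mathfrak a\ge1/2$ be real functions, and suppose*
$$
\partial_t\eta+\partial_x(V\eta)-\lambda(D)\phi=f_1,\qquad\partial_t\phi+V\partial_x\phi+\mathfrak a\eta=f_2. \tag{13}
$$
*For every $m\ge1$,*
$$
\|Y(t)\|_0\le\mathcal C\Big(\|Y(0)\|_0+\|Y(t)\|_{-m}+\int_0^t\big(\|Y\|_{-m}+\|f\|_0\big)\,dt'\Big),
$$
*where $\mathcal C$ is a polynomial, depending only on $m$, in the $C^{k(m)}_{t,x}$ norms of $V$ and $\mathfrak a$.*

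We recall the shape derivative formula [La]:
$$
d(G(h)\psi)[\dot h,\dot\psi]=G(h)(\dot\psi-B\dot h)-\partial_x(V\dot h).
$$
It implies that the linearization of (1) along any smooth curve $(h,\psi)(t)$ takes the form
$$
\partial_tY=\mathcal MY,\qquad Y=\mathcal S\binom{\dot h}{\dot\psi},\qquad
\mathcal S=\begin{pmatrix}1&0\\-B&1\end{pmatrix},\qquad
\mathcal M=\begin{pmatrix}-\partial_x\circ V&G(h)\\-\mathfrak a&-V\partial_x\end{pmatrix}, \tag{14}
$$
where $\mathfrak a=1+B_t+VB_x$.

We may assume that $s$ is large, and we apply Theorem 2 with $s+2$ in place of $s$. Below, exponents $C$ depend only on $A$ and $s$. We choose $M_1$, $M$, $m$, $\ell$ large, in this order.

**Linear stability.** Suppose $\partial_tw=DF(v)w+f$ on $[0,t_*]\subset[0,T]$. We claim that
$$
\sup\|w\|_{H^{-1}}\le\varepsilon^{-C}\mathfrak d,\qquad\mathfrak d=\|w(0)\|_{H^1}+\sup\|f\|_{H^1}. \tag{15}
$$
Let $Y$ correspond to $w$ as in (14), and put $\mathfrak n=\sup\|Y\|_0$, so that $\|w\|_{H^{-1}}\lesssim\mathfrak n$.

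The linearized equation preserves the symplectic form $\operatorname{Im}\int\bar w\,|D|^{-1/2}y$. Pairing $w$ with the functions $y$ of Theorem 2(c) and taking the supremum over $e$, we find
$$
\|\mathbf 1_{|D|\le K}\,w(t_1)\|_{L^2}\le\varepsilon^{-C}(\mathfrak d+\varepsilon^M\mathfrak n).
$$
Consequently $\|Y\|_{-m}\le C_m\varepsilon^{-C}\big(\mathfrak d+(\varepsilon^M+K^{2-m})\mathfrak n\big)$.

By Lemma 5(ii), (14) is (13) with an extra source of norm at most $C_m\varepsilon^{-C}\|Y\|_{-m}$. By Lemma 5(iii), the constant $\mathcal C$ is bounded in terms of $m$. Thus Lemma 6 gives
$$
\mathfrak n\le C_m\varepsilon^{-C}\big(\mathfrak d+(\varepsilon^M+K^{2-m})\mathfrak n\big).
$$
For large $M$ and $m$, and small $\varepsilon$, this proves (15).

**High derivatives.** Let $u$ be the true solution and $w=u-v$. We claim that
$$
\sup_{[0,t_*]}\|w\|_{H^{s-2}}\le\varepsilon^{M_1}\quad\Longrightarrow\quad\sup_{[0,t_*]}\|w\|_{H^{s-1}}\le\varepsilon^{-C}. \tag{16}
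$$
Write $U=(h,\psi)$ for the true solution, so that $\|U\|_{H^{s-2}}\le\varepsilon^{-C}$. Let $\mathcal L$ be the linearization of (1) at $U$, and let $\mathcal S,\mathcal M$ now refer to $U$. Closeness to $v$ gives $\mathfrak a\ge1/2$. By the equation and Lemma 5(i), any fixed number of space and time derivatives of the coefficients is bounded by $\varepsilon^{-C}$, provided $s$ is large.

For an operator $\mathsf A$ put
$$
\mathsf A^\sharp=\sum_{j=0}^{10}\binom sj(\operatorname{ad}_{\partial_x}^j\mathsf A)\,\partial_x^{-j},
$$
where $\partial_x^{-1}$ is a parametrix with smooth symbol. Differentiate (1) $s$ times, using translation invariance and the Faà di Bruno formula. The terms with at least $s-10$ derivatives on one factor sum to $\mathcal L^\sharp\partial_x^sU$, up to a smooth error. By Lemma 5(i), the differentials of the vector field map $H^7\times\dots\times H^7$ to $H^2$ with norm at most $\varepsilon^{-C}$. Hence the other terms are bounded by $\varepsilon^{-C}$ in $H^2$.

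The operator $\mathsf A^\sharp$ is a truncation of the Leibniz expansion of $\partial_x^s\mathsf A\partial_x^{-s}$. So $\sharp$ respects products, up to an error whose order is lower by 11. The bound for this error involves a number of derivatives of the coefficients that is independent of $s$. Apply $\sharp$ to the identity $\partial_t\mathcal S+\mathcal S\mathcal L=\mathcal M\mathcal S$. For $Y=\mathcal S^\sharp\partial_x^sU$ we get
$$
\|\partial_tY-\mathcal M^\sharp Y\|_0\le\varepsilon^{-C}.
$$
By (14) and Lemma 5(ii), $\mathcal M^\sharp$ is the generator of (13), minus $sV_x$, plus an operator of order $-1/2$ in the scale $\|\cdot\|_\sigma$.

We remove $sV_x$ with the weight $\zeta=(\partial_\alpha X)\circ X^{-1}$ from Theorem 2(d). It satisfies
$$
\tfrac12\le\zeta\le2,\qquad(\partial_t+V_v\partial_x)\zeta=(\partial_xV_v)\zeta .
$$
Differentiating $\partial_\alpha X=\exp\int\partial_xV_v(t,X)\,dt$ shows that its spatial derivatives are bounded by powers of $T$. The commutator $[\zeta^s,\lambda(D)]$ has order zero as a map from $\phi$ to $\eta$, hence order $-1/2$ in our scale. Therefore $\zeta^sY$ solves (13) with
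$$
\|f\|_0\le\varepsilon^{-C}\big(1+\|Y\|_{-1/2}+\varepsilon^{M_1}\|Y\|_0\big),
$$
where the last term comes from $V-V_v$. Lemma 6 with $m=1$ yields
$$
\sup\|Y\|_0\le\varepsilon^{-C}\big(1+\sup\|Y\|_{-1/2}+\varepsilon^{M_1}\sup\|Y\|_0\big).
$$
Since $\|Y\|_{-3}\le\varepsilon^{-C}$, interpolation gives $\|Y\|_0\le\varepsilon^{-C}$ when $M_1$ is large. This bounds $h$ and $\psi$ in $H^{s-1/4}$, and proves (16).

**The bootstrap.** Smooth data give a unique smooth local solution. It continues as long as $(h,\psi)$ is bounded in $H^{11/2}$ and $(V,B)$ in $H^5$; see [ABZ] and [BFP, Theorem 1.3], rescaled to $\mathbb T_R$. Assume that on $[0,t_*]$
$$
\|w\|_{H^{-1}}\le\varepsilon^{M/2},\qquad\|w\|_{H^{s-2}}\le\varepsilon^{M_1}.
$$
By (16) and interpolation, for $s\ge36$,
$$
\|w\|_{H^8}^2\le\varepsilon^{3M/4-C},\qquad\|w\|_{H^{s-2}}\le\varepsilon^{M/(2s)-C}.
$$
Theorem 2(b) and Lemma 5(i) give $\partial_tw=DF(v)w+f$ with $\|f\|_{H^1}\le\varepsilon^M+\varepsilon^{-C}\|w\|_{H^8}^2$. Then (15) gives $\|w\|_{H^{-1}}\le\varepsilon^{3M/4-C}$. For large $M$ both assumptions are strictly improved, so they hold up to time $T$. Since $s$ is arbitrary, Sobolev embedding and Theorem 2(a) prove Theorem 1.

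For Corollary 1, Gaussian tail bounds and a net give $\sup_{t\le T}\|u_{\rm lin}\|_{C^s}\le\varepsilon^{1-\delta/50}$ with high probability. This yields the first estimate. The second follows from Parseval's identity and the Cauchy–Schwarz inequality, because the Fourier coefficients of $u_{\rm lin}$ have constant modulus. ∎

## 5 Concluding remarks

We expect the exponent 4 in Theorem 1 to be optimal for approximation by a linear wave with deterministic frequencies. Heuristically, fluctuations of the Stokes shift produce random phases with variance of order $\varepsilon^4t$, up to logarithms. We do not prove this, and the solution itself may live longer. The four-wave collision term vanishes for this system, which is consistent with the frozen spectrum of Corollary 1.

For a two-dimensional surface the collision term does not vanish. The sink removed in Lemma 2 is then truly resonant, and that case is not covered by our argument.

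## A The normal form: proof of Lemma 1

The Taylor terms of $G$ satisfy $G_0=|D|$ and the recursion [CS1]
$$
G_j=D\frac{h^j}{j!}D|D|^{j-1}-\sum_{i=1}^jG_{j-i}\frac{h^i}{i!}|D|^i .
$$
So in the variables $(h,\psi)$, with momenta $\xi_i$, the form $H_j$, $j\ge3$, has two $\psi$-legs $a,b$ and a symbol
$$
|\xi_a||\xi_b|\,\mathsf L(\xi). \tag{17}
$$
For fixed signs of the $\xi_i$, the factor $\mathsf L$ is a polynomial in the partial sums of the $\xi_i$ and their absolute values. It is homogeneous of degree $j-3$. In the variables $a_k$, the prefactor becomes $|\xi_a|^{1/2}|\xi_b|^{1/2}$. The symbols in these variables are real, by the symmetry $(x,\psi)\mapsto(-x,-\psi)$.

Following [CS2], take $\chi_3$ to be a multiple of $\int(\mathbb Hh)^2|D|\psi$. Using $2\mathbb H(f\,\mathbb Hf)=(\mathbb Hf)^2-f^2$, along the linear flow one finds
$$
\frac d{dt}\int(\mathbb Hh)^2|D|\psi=-\int h\big(\psi_x^2-(|D|\psi)^2\big).
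$$
The right side is proportional to $H_3$, so we can arrange $L_{\chi_3}H_2=-H_3$. The terms $H_j'$, $j\ge4$, of $e^{\varepsilon L_{\chi_3}}\mathcal H$ are then combinations of the $L_{\chi_3}^lH_i$ with $i\ge3$. They still have the form (17), since each contracted $\psi$-leg supplies a factor $|\xi|$, which absorbs the sign of that momentum.

Let the momentum of one $h$-leg tend to zero from one side. The symmetrized symbol of $H_i$, $i\ge3$, tends to zero, because $G(h+c)=G(h)$. That of $\chi_3$ tends to a multiple of the symbol of $\int h\psi_x$, which commutes with every form. This limit obeys the Leibniz rule on brackets, so the symbol of $H_j'$ tends to zero.

Since $\mathsf L$ is Lipschitz in each sign sector, it follows that $\mathsf L\prec|\xi_i|$ for every $h$-leg. Hence $H_4'$ has symbol $\prec\Pi^2$, with gradient $\prec\mu^{-1/2}$, and $H_5'$ has symbol $\prec\prod|k_i|^{1/3}\prec\Pi$. The same argument bounds the symbols of $G_1\psi$ and $G_2\psi$ by $\Pi^2$.

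Let $Z_4$ be the part of $H_4'$ with two legs of each sign and $k_1k_2k_3k_4>0$. We remove the rest by $\chi_4$, dividing by $\Omega_0=\sum\sigma_i\omega_i$, where $\omega_i=\omega(k_i)$. If at least three legs have the same sign, concavity gives $|\Omega_0|\gtrsim\mu^{1/2}$, and the quotient is $\prec1$.

Up to symmetry, there remains the sector $k_1+k_2=k_3+k_4$, $k_4<0<k_1,k_2,k_3$. Here we use the following result [DZ, CW], stated in [BFP, Theorem 1.4]. For $R=1$, in the actions $|z_k|^2=\pi|u_k|^2/\omega(k)$, the resonant quartic part of the normal form of $H$ contains only products $|z_k|^2|z_{k'}|^2$. For $|k|\ne|k'|$, the coefficient of this product is $kk'\min(|k|,|k'|)/\pi$.

In our sector all partial sums have fixed signs, so the symbol is a homogeneous polynomial in $\omega_1,\dots,\omega_4$. By the cited result it vanishes at the resonances
$$
(\omega_1,\omega_2,\omega_3,\omega_4)=(j+1,\ j^2+j,\ j^2+j+1,\ j),\qquad j\ge1 .
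$$
Substituting $\omega_3=\omega_1+\omega_2-\omega_4$ changes it by a multiple of $\Omega_0$. The resulting polynomial vanishes at infinitely many projective points of the irreducible conic $\omega_1\omega_2=\omega_4(\omega_1+\omega_2)$. It is therefore divisible by
$$
2\big(\omega_1\omega_2-\omega_4(\omega_1+\omega_2)\big)=(\omega_1+\omega_2-\omega_4)^2-\omega_3^2,
$$
which is again a multiple of $\Omega_0$. So the quotient is $\prec1$ here too.

This proves (i), and also (iii), since $Z_5=H_5'$. Finally, the cited coefficients and homogeneity show that $\omega(k)$ times the symbol of $\Delta Z_4$ is a Riemann sum for $\gamma(k)$, with $n_0$ in place of $n$, apart from the terms $k'=\pm k$. The error is $\prec|k|/R$, which gives (ii). ∎

## B Proof of Lemma 2

From its definition, $\gamma(0)=0$, $\gamma'$ is Lipschitz, and $\gamma'''$ is bounded on each half-line. Thus
$$
\nu^{(j)}(k)=(1+o(1))\,\omega^{(j)}(k),\qquad j\le3,\quad0<|k|\le CK. \tag{18}
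$$
Apply (5) to $e^\Delta H_{\rm int}$. By Lemma 1(ii), the quadratic term with prefactor $\varepsilon^2$ has coefficient $\prec\varepsilon^2/R$, so it gives vertices of order 6. The only vertices of order 2 come from $Z_4$ itself.

Let $L'$ consist of all terms except the sink of $Z_4$, whose coefficient is $i\varepsilon^2\tau\Gamma$ with $\Gamma=\Gamma_{\{1,2,3,4\}}$. Define $\mathcal D$ by the coefficient $-\varepsilon^2\tau\Gamma/\Omega$. We claim that, for $k_1k_2k_3k_4>0$, the quotient extends across $\Omega=0$ and
$$
|k_1-k_3||k_1-k_4|\prec|\Omega|,\qquad\Gamma/\Omega\prec1,\qquad\nabla(\Gamma/\Omega)\prec1/\mu. \tag{19}
$$

If all frequencies have the same sign, we may assume by symmetry that they are $k_1$, $k_3=k_1-q$, $k_4=k_1-p$ and $k_2=k_1-q-p>0$, with $q,p\ge0$. Both $\Omega$ and $\Gamma$ vanish when $qp=0$. Hence $\Omega/qp$ and $\Gamma/qp$ are averages, over a rectangle, of
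$$
\partial_q\partial_p\Omega=\nu''(k_2)\asymp-k_2^{-3/2}\qquad\text{and}\qquad\partial_q\partial_p\Gamma\prec k_2^{-3/2}.
$$
One more derivative costs at most $1/\mu$. This gives (19).

Otherwise we may assume $k_1,k_3>0>k_2,k_4$, with $k_3=k_1-q$ and $k_4=k_2+q$. Both functions vanish at $q=0$. Moreover $\partial_q\Omega\asymp|k_3|^{-1/2}+|k_4|^{-1/2}$ and $\partial_q\Gamma\prec\partial_q\Omega$. Averaging in $q$ gives (19) again.

So $\mathcal D$ is a vertex of order 2, and all its frequencies are $O(K_0)$. Its commutator with a vertex contracts $l\ge1$ outgoing legs with legs of $\mathcal D$. This leaves $l-1$ normalized sums, raises the order by 2, and preserves the parity of the degree. Statements (i) and (ii) follow.

Sinks of order 4 come from $e^\Delta Z_6$, or from commutators of $\mathcal D$ with vertices of order 2. Call a configuration *paired* if $k_i=k_{i'}$ in each pair. For the first kind of sink, the factor $\Gamma_I$ is $\frac12$-Hölder and vanishes on paired configurations, which gives (iii).

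For the second kind, $\tau$ and $\tau\Gamma/\Omega$ are $\prec\mu^{1/2}$, with gradients $\prec\mu^{-1/2}$. Extended by zero, they are $\frac12$-Hölder, and so is the symmetrized symbol $m$ of the sink. This symbol is imaginary, since that of $\mathcal D$ is real and those of the vertices of order 2 are imaginary. The sum of these sinks commutes with complex conjugation, so $m(-\sigma,k)=\overline{m(\sigma,k)}=-m(\sigma,k)$. On a paired configuration, reversing all signs only permutes the legs. Hence $m$ vanishes there, and (iii) follows. ∎

## C Proof of Lemma 4

Rescaling frequencies by $CK$ costs only powers of $K$, so we assume $|k_i|\le1$. By (18), $|\nu'|\gtrsim1$ and $|\nu'(k)-\nu'(k')|\gtrsim|k-k'|$.

**Estimates at one node.** To *vary* a group of legs means to apply $\operatorname{Av}$ with their total momentum and all other legs fixed. When a pair varies, $\Omega$ has boundedly many intervals of monotonicity, and slope $\gtrsim|k_1-k_2|$. Since $T\le R$,
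$$
\operatorname{Av}\mathbf 1_{|k_1-k_2|\ge\eta}\,\Lambda^2\prec1/\eta. \tag{20}
$$
We deduce four bounds.

1. *If three legs vary, $\operatorname{Av}\Lambda^2\prec1$.* Suppose their largest frequency difference is about $\eta$. Since the sum of their signs is odd, each frequency lies in a fixed interval of length $O(\eta)$. Apply (20) to the extreme pair, and then sum over the third leg and over dyadic $\eta$. For $\eta\le T^{-1/2}$, use $\Lambda^2\le T$.

2. *If a pair of equal signs varies, $\operatorname{Av}\Lambda\prec1$.* The set $|k_1-k_2|\asymp\eta$ has length $O(\eta)$. Use (20) and the Cauchy–Schwarz inequality, or $\Lambda\le T^{1/2}$ when $\eta\le T^{-1/2}$.

3. *If a pair of opposite signs varies, with $k_1-k_2=Q$, then $|Q|^{1/2}\operatorname{Av}\Lambda\prec1$.* This is immediate from (20).

4. *In degree 3, $\Pi\Lambda\lesssim1$. In degree 5, $\operatorname{Av}\Pi\Lambda\prec1$ when any pair varies.*

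The first part of bound 4 is the three-wave inequality $|\Omega|\gtrsim\mu^{1/2}$. It follows from $\sqrt a+\sqrt b-\sqrt{a+b}\gtrsim\sqrt{\min(a,b)}$ and the Lipschitz bound on $\gamma$.

For the second part, bounds 2 and 3 leave only a pair of opposite signs with $|Q|\ll\Pi^2$. Let $\mu'$ and $\mu''$ be the smallest and largest moduli of the other three frequencies. Change the largest by $\pm Q$, so that these three momenta sum to zero. Their phase changes by $O(|Q|/\sqrt{\mu''})$, and the pair contributes $O(|Q|/\sqrt{|k_1|})$. Both are $\ll\sqrt{\mu'}$. Hence $|\Omega|\gtrsim\sqrt{\mu'}\ge\Pi^2$, as required.

Now consider the roots in case (ii) of Lemma 3. For a linear root, $\Pi\Lambda\lesssim1$. A cubic root has five legs, two of them dummy. Bound 1 holds for any three of them, because $|\nu'|\gtrsim1$ when a true leg varies against a dummy one. If two true legs vary, then $\operatorname{Av}\Pi\Lambda\prec1$. Indeed, in the only case not covered by bounds 2 and 3, we have $|Q|\ll\Pi^2$, and so $|\Omega|\gtrsim|k_3|^{1/2}$.

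**Components without odd nodes.** All weights are $\prec1$, which settles the component of the roots. Any other heavy component contains a sink or a source $v$. If $v$ is static, or has order at least 6, its weight is $\prec T^{-1/2}$. Otherwise its weight is $T^{-1/2}|m_v|\Lambda_v$.

Group the legs of $v$ according to the connected pieces left after removing $v$. Each group can be varied, using cycles through its piece, and each has even size by parity. If a group has at least four legs, or two legs of equal sign, use bound 1 or 2. Otherwise every group is a pair of opposite signs, whose difference $Q$ is fixed by the link momenta. Apply bound 3 to the pair with the largest $|Q|$, together with Lemma 2(iii). In all cases the total is $\prec T^{-1/2}$.

**Components with odd nodes.** Let there be $j$ odd nodes; $j$ is even. *Mark* the dynamic nodes of order 3 and degree 5, and the cubic roots of case (ii). Extract a factor $T^{-1/4}$ from every odd node other than a root. By Lemma 2(ii) and bound 4, the remaining weights are $\prec\Pi\Lambda$ at marked nodes and $\prec1$ elsewhere. It thus suffices to show
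$$
\operatorname{Av}\prod_{v\ \rm marked}\Pi_v\Lambda_v\prec T^{(j-2)/4}. \tag{21}
$$

At each unmarked node, divide the legs into pairs, leaving one over if the degree is odd, and fix the total momentum of each pair. Each pair then merely continues an edge, with a fixed shift of momentum. This reduces (21) to graphs whose nodes are either marked, of degree 5, or unmarked, of degree 1. If the graph falls apart, the bounds for its pieces multiply to a better bound. So assume it is connected.

Order the nodes in any way, with marked roots first and last. Let $f^+(v)$ be the increase in the number of independent cycles when $v$ is added to the subgraph of later nodes. Define $f^-(v)$ using earlier nodes. Each of $\sum f^\pm$ equals the cycle rank, so
$$
\sum_v\big(f^+(v)+f^-(v)\big)=\sum_v\deg v-2j+2 .
$$
Every node satisfies $f^++f^-\le\deg v-1$. Call a marked node *bad* if $f^++f^-\le2$. The identity shows that at most $(j-2)/2$ nodes are bad. We bound each of their weights by $T^{1/2}$, which produces the right side of (21).

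For the other marked nodes, apply the Cauchy–Schwarz inequality to obtain two sums. If $f^-=0$, put $\Lambda_v^2$ in the first. If $f^+=0$, put it in the second. Otherwise put $\Pi_v\Lambda_v$ in both.

Evaluate the first sum from the last node to the first, summing at $v$ over its $f^+(v)$ new cycles. These cycles avoid all earlier nodes. If $f^-=0$, then $f^+\ge3$, so at least three legs enter one connected piece of the later subgraph, and bound 1 applies. If $f^\pm\ge1$, a pair varies and bound 4 applies. For a root, this last case forces a loop made of two true legs, and we vary that pair. So the first sum is $\prec1$. The second is treated in the opposite order. ∎

## D Proof of Lemmas 5 and 6

**Proof of Lemma 5.** Flattening the domain by $y\mapsto y-h(x)$ turns Laplace's equation into
$$
\operatorname{div}(\mathsf A\nabla\Phi)=0,\qquad\mathsf A=\begin{pmatrix}1&-h_x\\-h_x&1+h_x^2\end{pmatrix}.
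$$
For small complex $h_x\in C^{k+1}$, a Neumann series solves this with $\nabla\Phi\in L^2_yH^{k+1}_x$, uniformly in $R$. The formula $\int\phi\,G(h)\psi=\iint\mathsf A\nabla\Phi\cdot\nabla e^{y|D|}\phi$ then gives (i).

For (ii), let $f=\psi+i\vartheta$ be the trace of the complex potential, so that $\vartheta_x=-G(h)\psi$. Let $Z(x)=x+ih(x)$. Take the imaginary part of the periodic Plemelj formula for $f$ and differentiate. This gives
$$
(|D|-G(h))\psi(x)=\frac1\pi\operatorname{Re}\int_{\mathbb T_R}\partial_x\partial_{x'}\log\frac{\sin\big((Z(x)-Z(x'))/2R\big)}{\sin\big((x-x')/2R\big)}\,f(x')\,dx' .
$$
The quotient has real part at least 1, and its derivatives up to order $2m+4$ are bounded uniformly in $R$. By (i), $\|f\|_{L^2}\lesssim R\|\psi\|_{H^{3/2}}$ when $\vartheta$ has zero mean. So $G(h)-|D|$ maps $H^{3/2}$ to $H^{2m+2}$ with norm at most $C_mR^C$. Symmetry and interpolation give (ii).

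For (iii), each $G_j(h)\psi$ is obtained from $v$ by products and by Fourier multipliers homogeneous of degree $1/2$ or $1$. Such multipliers map $C^{k+2}$ to $C^k$ uniformly in $R$. By (i) and Cauchy's inequalities, the remainder after $j$ terms is $O(R^{1/2}\varepsilon^{j/2})$, together with its derivatives. Take $j>A+1$. ∎

**Proof of Lemma 6.** We use the standard pseudodifferential calculus on $\mathbb R$ with periodic symbols. Its bounds on $\mathbb T_R$ are uniform in $R$, and polynomial in finitely many seminorms. Put
$$
\mathsf z_\pm=\lambda(D)^{-1/4}\mathfrak a^{1/4}\eta\pm i\lambda(D)^{1/4}\mathfrak a^{-1/4}\phi,\qquad\mathsf E=\operatorname{diag}(1,-1).
$$
Without sources, (13) becomes $\partial_t\mathsf z=\mathsf G\mathsf z$, with
$$
\mathsf G=-V\partial_x-i\sqrt{\mathfrak a}\,\lambda(D)^{1/2}\,\mathsf E+(\text{order }0).
$$
Conservation of the symplectic form reads $\mathsf G^*\mathsf E+\mathsf E\mathsf G=0$. Thus the diagonal entries of $\mathsf G$ are skew-adjoint, and its off-diagonal entries are $\mathsf N$ and $\mathsf N^*$ for some $\mathsf N$.

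Suppose $\mathsf N$ has order $-j/2$, with $j\ge0$. Set
$$
\mathsf Y=\begin{pmatrix}0&\mathsf y\\\mathsf y^*&0\end{pmatrix},\qquad\mathsf y=\tfrac i2\,\mathfrak a^{-1/2}\lambda(D)^{-1/2}\,\mathsf N .
$$
The substitution $\mathsf z\mapsto e^{\mathsf Y}\mathsf z$ preserves the symplectic identity. The commutator of $\mathsf Y$ with the term of order $1/2$ cancels $\mathsf N$ to leading order. All other new terms, including $\partial_t\mathsf Y$ and $[\mathsf Y,V\partial_x]$, have order at most $-(j+1)/2$.

Perform $2m$ such steps, truncating each exponential at a sufficiently high order. We obtain $\mathsf P=I+(\text{order }-1/2)$ such that $\mathsf P\mathsf z$ solves an equation with skew-adjoint generator, up to an error bounded in $L^2$ by $\mathcal C(\|\mathsf z\|_{H^{-m}}+\|f\|_0)$. The $L^2$ energy estimate, together with $\|\mathsf z\|_{L^2}\le\mathcal C(\|\mathsf P\mathsf z\|_{L^2}+\|\mathsf z\|_{H^{-m}})$, concludes the proof. ∎
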